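\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\even}{\operatorname{even}}
\newcommand{\odd}{\operatorname{odd}}

\begin{document}
\title{On parity assignments, even cycles and disjoint paths in max algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent This paper is concerned with optimization problems of max algebra
whose optimal solutions no diagonal scaling can expose. The basic one is the
parity assignment problem, which asks for the best even and the best odd
permutation of a matrix. We solve it in randomized polynomial time for weights
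written in binary. We do the same for the minimum weight even directed cycle,
for the shortest two disjoint paths in an undirected graph, and for optimal
perfect matchings under congruence and polynomial constraints of fixed modulus
and degree. These results come from one theorem. Suppose that a multiaffine
polynomial can be evaluated efficiently, and that for some fixed $d$ its
coefficients with respect to any $d$ variables satisfy a nontrivial homogeneous
equation. Then a heaviest monomial can be found in randomized polynomial time.
\end{abstract}

\section{Introduction}

This paper is concerned with what can replace visualization scaling when the
assignment problem has a side constraint. Sergeev, Schneider and Butkovi\v{c}
\cite{SSB} describe scalings which bring the entries on optimal permutations to
a common value and all other entries strictly below it. The
\emph{parity assignment problem} \cite{But08} asks for a best even and a best odd
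permutation. Their weights form the \emph{bideterminant} of the matrix, and no
scaling exposes the smaller of the two. Our goal is to solve this problem, and
several related ones, in time polynomial in the number of digits of the weights,
see Theorems \ref{main}, \ref{matching}, \ref{parity} and \ref{paths}.

Section 2 introduces the visualized form of a polynomial, which consists of its
nearly optimal terms, and certain matrices of partial derivatives, called
flattenings.

The main results are in Sections 3 and 4. In Section 3 we show that if the
flattenings are rank deficient, then the visualized form can be recovered from
its derivatives of bounded order at one random point. This description does not
grow with the weights, so the weights can be read one binary digit at a time,
see Theorems \ref{main} and \ref{dependent}.

In Section 4 we verify rank deficiency for polynomials derived from Pfaffians.
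This gives randomized polynomial algorithms for the parity assignment problem,
for the minimum weight even directed cycle, for the shortest two disjoint paths,
and for the shortest cycle through a fixed number of prescribed nodes.

The closest earlier results are the algebraic algorithms of Bj\"orklund and
Husfeldt \cite{BH} for two disjoint paths and of Bj\"orklund, Husfeldt and Kaski
\cite{BHK} for even cycles. Like the matching algorithms of \cite{MVV,CGM}, they
record lengths as exponents of an indeterminate, so their time is polynomial in
the values of the weights. As far as we know, both problems have remained open
for weights written in binary. Our algorithms are of Monte Carlo type, and the
exponents in their running times are far too large for practical use.

\section{Visualized forms and flattenings}

We use max algebra in its additive form, with $a\oplus b=\max(a,b)$ and
$a\otimes b=a+b$. The weight of a permutation $\pi$ in a matrix $A=(a_{ij})$ over
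$\Z\cup\{-\infty\}$ is $\sum_i a_{i\pi(i)}$, and a \emph{scaling} adds constants
to the rows and columns of $A$.

Throughout, $m\geq2$, $[m]=\{1,\ldots,m\}$ and
$\binom{a}{\leq k}=\sum_{i=0}^k\binom ai$. For $X\subseteq[m]$ we write
$x^X=\prod_{e\in X}x_e$ and $\partial_X=\prod_{e\in X}\partial/\partial x_e$, and
$1_X$ is the incidence vector of $X$. A polynomial $F=\sum_X c_Xx^X$ is called
\emph{multiaffine}, and $\supp F=\{X\mid c_X\neq0\}$. For such a polynomial
\begin{equation}\label{diff}
\partial_XF(a)=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}F(a+1_Y).
\end{equation}
The letter $\F$ denotes a finite field with $N$ elements, and random points are
uniformly distributed. We often use the Schwartz--Zippel lemma \cite{Sch}: a
nonzero polynomial of degree $k$ over $\F$ vanishes at a random point with
probability at most $k/N$.

Let $F\neq0$ be multiaffine over $\F$ and let $w\in\Z^m$. Put
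$w(X)=\sum_{e\in X}w_e$ and
\[
\tau(w)=\max\{w(X)\mid X\in\supp F\}.
\]
Thus $\tau$ is the maxpolynomial with the same support as $F$. With a new
indeterminate $t$, define
\[
F^w=t^{\tau(w)}F(t^{-w_1}x_1,\ldots,t^{-w_m}x_m)
=\sum_{X}c_X\,t^{\tau(w)-w(X)}x^X .
\]
The \emph{visualized form} $P^w$ is obtained from $F^w$ by deleting the terms of
degree at least $m$ in $t$. We write $P^w=\sum_{i<m}t^iP^w_i$, and we also regard
$P^w$ as a polynomial over the ring $R=\F[t]/(t^m)$. Note that $P^w_0$ is the sum
of the optimal terms of $F$, and that $P^0=F$.

If $F$ is the determinant, then a visualization scaling \cite[Section 3]{SSB}
gives a short description of $P^w$: scale the matrix and discard the entries
that lie far below the top value. For general $F$ we will need another
description. First we observe that visualized forms are suited to the bit
scaling method of \cite{EK,Gab}.

\begin{proposition}\label{double}
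Let $w=2v+b$ with $v\in\Z^m$ and $b\in\{-1,0,1\}^m$. Write $s^{-b}x$ for the
vector $(s^{-b_e}x_e)_e$, and let $Q(t,x)=\sum_{i<m}t^{2i}P^v_i(t^{-b}x)$.
\begin{itemize}
\item[1.] If $\mu$ is the least exponent of $t$ in $Q$, then
$\tau(w)=2\tau(v)-\mu$ and $P^w\equiv t^{-\mu}Q \pmod{t^m}$.
\item[2.] For $y\in\F^m$, the Laurent polynomial $Q(t,y)$ can be computed in
$m^{O(1)}$ field operations from the values $P^v(s^{-b}y)$ at any $m+1$ distinct
nonzero $s\in\F$.
\end{itemize}
\end{proposition}
\begin{proof}
1.: $Q$ is the sum of the terms $c_Xt^{2\tau(v)-w(X)}x^X$ with $\tau(v)-v(X)<m$.
Let $X_0\in\supp F$ be optimal for $v$. If $\tau(v)-v(X)\geq m$, then
\[
\tau(w)-w(X)\geq w(X_0)-w(X)\geq 2m+b(X_0)-b(X)\geq m .
\]
So every $X$ occurring in $P^w$ occurs in $Q$, and both claims follow.

2.: The exponents of $s$ in $P^v_i(s^{-b}y)$ lie in a known interval of length at
most $m$. Hence these Laurent polynomials can be found by interpolation.
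\end{proof}

Direct iteration of Prop.~\ref{double} multiplies the work by $m+1$ for each
digit of $w$. We will avoid this by using a property of $F$ which every $F^w$
inherits.

Let $F$ be multiaffine over any field $K$, let $S\subseteq[m]$ and $j\geq1$. The
\emph{flattening} $H_F(S,j)$ is the matrix with entries $\partial_{U\cup T}F$,
whose rows are indexed by all $U\subseteq S$ and whose columns are indexed by the
sets $T\subseteq[m]\setminus S$ with $|T|\leq j$. Let $\rho_F(d,j)$ be its
greatest rank over $K(x)$ among the sets $S$ with $|S|=d$, and put
$\rho_F(d,j)=0$ if $d>m$. When $S$ is understood we write
$F=\sum_{U\subseteq S}x^UF_U$, where the $F_U$ do not involve the variables in $S$.

\begin{proposition}\label{basic}
\begin{itemize}
\item[1.] $H_F(S,j)$ has the same rank as the matrix $(\partial_TF_U)_{U,T}$.
\item[2.] $\rho_{F+G}\leq\rho_F+\rho_G$, and $\rho_F$ does not increase when
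constants are substituted for some variables.
\item[3.] If $K=\F$ and $F^w$ is regarded as a polynomial over $\F(t)$, then
$\rho_{F^w}=\rho_F$.
\end{itemize}
\end{proposition}
\begin{proof}
1.: We have $\partial_{U\cup T}F=\sum_{U\subseteq U'\subseteq S}x^{U'\setminus U}
\partial_TF_{U'}$, which is a unitriangular transformation of rows.
2.: Flattenings are linear in $F$, and a substitution specializes a submatrix.
3.: The flattenings of $F^w$ arise from those of $F$ by a field extension, an
invertible change of variables, and multiplication of rows and columns by powers
of $t$.
\end{proof}

We call $F$ \emph{$D$-deficient} if there are positive integers $d<D$ and $j$
such that
\begin{equation}\label{def}
\rho_F(d,j)<2^d\leq\binom{D-d}{\leq j}.
\end{equation}
In algorithms, the numbers $d$ and $j$ are given together with $D$.

\begin{proposition}\label{algdep}
Suppose that for every $S$ with $|S|=d$ the $2^d$ polynomials $F_U$ satisfy a
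nontrivial homogeneous polynomial equation over $\F$. Then $F$ is
$(d+2^d)$-deficient, with $j=1$.
\end{proposition}
\begin{proof}
Let $\Phi=(F_U)_U$, and take a nonzero homogeneous $h$ of least degree with
$h(\Phi)=0$. Some partial derivative of $h$ is a nonzero polynomial. Otherwise,
as $\F$ is perfect of some characteristic $p$, the polynomial $h$ would be the
$p$th power of an equation of smaller degree. By minimality, the vector
$\nabla h(\Phi)$ is therefore nonzero. It is orthogonal to $\Phi$ by Euler's
identity, and to each $\partial_e\Phi$ by the chain rule. Hence
$\rho_F(d,1)<2^d$ by Prop.~\ref{basic} part 1.
\end{proof}

Ranks of matrices of partial derivatives are a standard tool for circuit lower
bounds \cite{NW}. The algebraic dependence of the coefficients $F_U$ was used for
the same purpose by Kalorkoti \cite{Kal}.

\section{Rank deficiency and weight scaling}

In this section $F\neq0$ is a $D$-deficient polynomial over $\F$, with $d$ and
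$j$ as in \eqref{def}. For $w\in\Z^m$ and $a\in\F^m$, the \emph{jet} of $P^w$ at
$a$ is the list
\[
J^w(a)=\bigl(\partial_YP^w(a)\bigr)_{|Y|<D}.
\]
It consists of $m^{O(D)}$ elements of $R$, whatever the size of $w$. The next
lemma says that a jet usually determines the derivatives of the next order. It
is essential that no powers of $t$ are lost in the process.

\begin{lemma}\label{corner}
Let $X\subseteq[m]$ and $|X|=D$. There is a deterministic procedure, independent
of $F$ and $w$, which takes $J^w(a)$, performs $m^{O(D)}$ field operations, and
returns $\partial_XP^w(a)$ for all but a fraction at most $D/N$ of the points
$a\in\F^m$.
\end{lemma}
\begin{proof}
Split $X=S\cup B$ with $|S|=d$ and $|B|=D-d$. Put $G=F^w$ and write
\[
G=\sum_{U\subseteq S}x^UG_U,\qquad G_U=\sum_{T\subseteq B}g_{UT}\,x^{B\setminus T},
\]
where the $g_{UT}$ are polynomials in $t$ and the variables outside $X$. Below,
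rows are indexed by all $U\subseteq S$, and columns by the sets $T\subseteq B$
with $|T|\leq j$. There are $2^d$ rows and, by \eqref{def}, at least $2^d$ columns.

We first show that $C=(g_{UT})$ has rank less than $2^d$. Let $G_{UT}$ be $G_U$
with the variables in $T$ set to zero. Then
$G_{UT}=\sum_{T'\subseteq T}(-x)^{T'}\partial_{T'}G_U$. By Prop.~\ref{basic}
parts 1 and 3, all minors of order $2^d$ of $(G_{UT})$ vanish. In the variables
in $B$, column $T$ of this matrix has degree at most $|B\setminus T|$, and its
homogeneous part of that degree is $x^{B\setminus T}$ times column $T$ of $C$.
Taking the corresponding homogeneous part of each minor, we see that all minors
of order $2^d$ of $C$ vanish.

Now fix the coordinates of $a$ outside $X$ and substitute them in $C$. We get a
matrix over $\F[t]$ with dependent rows and dependent columns. So there are
vectors $\alpha$ and $\beta$ over $\F[t]$, neither divisible by $t$, with
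$\alpha C=0$ and $C\beta=0$. They do not depend on the coordinates of $a$ in $X$.

Let $M$ be the matrix with entries
$M_{UT}=\partial_{U\cup(B\setminus T)}G(a)$. Taylor's formula gives
\[
g_{UT}=\sum_{U\subseteq U'\subseteq S}\ \sum_{T'\subseteq T}
(-a)^{U'\setminus U}\,M_{U'T'}\,(-a)^{T\setminus T'} .
\]
That is, $C=EME'$ with unitriangular $E$ and $E'$. Hence $(\alpha E)M=0$ and
$M(E'\beta)=0$. Consider the two coordinates
\[
(\alpha E)_S=\sum_U\alpha_U(-a)^{S\setminus U},\qquad
(E'\beta)_\emptyset=\sum_T\beta_T(-a)^T .
\]
Modulo $t$, their product is a nonzero polynomial of degree at most $D$ in the
coordinates of $a$ in $X$. So, except with probability at most $D/N$, both are
units of $R$. Suppose that they are.

Reduce $M$ modulo $t^m$, and put row $S$ and column $\emptyset$ last:
\[
M=\begin{pmatrix}M'&p\\ q&z\end{pmatrix},\qquad z=\partial_XP^w(a).
\]
All entries other than $z$ belong to $J^w(a)$. We have shown that, over $R$, the
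last row is a combination of the other rows and the last column is a combination
of the other columns. Thus $\lambda M'=q$ has a solution $\lambda$ over $R$, and
there is $\lambda'$ with $p=M'\lambda'$ and $z=q\lambda'$. For \emph{every}
solution $\lambda$ we obtain
\[
\lambda p=\lambda M'\lambda'=q\lambda'=z .
\]
The procedure solves $\lambda M'=q$, which is a linear system over $\F$ with at
most $m2^D$ equations and unknowns, and returns $\lambda p$. If there is no
solution, it returns $0$.
\end{proof}

The use of a random shift to concentrate rank in derivatives of low order is due
to Agrawal, Saha and Saxena \cite{ASS}. Vanishing minors of flattenings are used
to express some entries of a tensor through others by Draisma and Kuttler \cite{DK}.

We now show that one jet describes the whole visualized form. Put
$\eta=m^22^m/N$.

\begin{proposition}\label{program}
There is a deterministic procedure, independent of $F$ and $w$, which takes $a$,
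$J^w(a)$ and $y\in\F^m$, and performs $m^{O(D)}$ field operations. For independent
random $a$ and $y$ it returns $P^w(y)$ with probability at least $1-\eta$.
\end{proposition}
\begin{proof}
Let $a^i=(y_1,\ldots,y_i,a_{i+1},\ldots,a_m)$, so that $a^0=a$ and $a^m=y$. Given
$J^w(a^{i-1})$, find all derivatives of order $D$ at $a^{i-1}$ by
Lemma~\ref{corner}. If $|Y|<D$ and $i\notin Y$, then
\[
\partial_YP^w(a^i)=\partial_YP^w(a^{i-1})+(y_i-a_i)\,\partial_{Y\cup\{i\}}P^w(a^{i-1}).
\]
If $i\in Y$, then $\partial_YP^w$ has the same value at both points. This gives
$J^w(a^i)$, and the last jet contains $P^w(y)$. Each $a^i$ is uniformly
distributed. The lemma is used at most $m2^m$ times, and only if $D\leq m$, so the
probability of an error is at most $\eta$.
\end{proof}

\begin{theorem}\label{main}
Let $F\neq0$ be a $D$-deficient polynomial in $m$ variables over $\F$, given by an
oracle for its values on $\F^m$. Let $w\in\Z^m$ satisfy $|w_e|<2^L$ for all $e$,
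and let $N\geq400(L+m)^2\,2^{8m}$. There is a randomized algorithm which, with
probability at least $19/20$, finds $X\in\supp F$ maximizing $w(X)$. It uses
$(L+m)\,m^{O(D)}$ oracle calls, field operations and operations on integers of
$O(L+m)$ digits.
\end{theorem}
\begin{proof}
Replace $w_e$ by $2^mw_e+2^{e-1}$. A set that is optimal for the new weights is
optimal for the old ones, and it can be read off from $\tau(w)$ modulo $2^m$. So
it suffices to compute $\tau(w)$, where now $|w_e|<2^{L+m}$.

For $0\leq\ell\leq L+m$, let $w^\ell$ be $w/2^{L+m-\ell}$ with all coordinates
rounded towards zero. Then $w^0=0$, $w^{L+m}=w$ and
$w^\ell-2w^{\ell-1}\in\{-1,0,1\}^m$. Stage $\ell$ of the algorithm produces an
integer and a program. We call the stage \emph{successful} if the integer is
$\tau(w^\ell)$ and the program evaluates $P^{w^\ell}$ correctly on all but a
fraction at most $\sqrt\eta$ of $\F^m$. Stage $0$ produces $0$ and the oracle,
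and is successful.

At stage $\ell\geq1$, put $v=w^{\ell-1}$ and $b=w^\ell-2v$, and draw a new random
point $a$. Using the program of stage $\ell-1$ and Prop.~\ref{double} part 2,
compute $Q(t,a+1_Y)$ for all $Y$ with $|Y|<D$. Take for $\mu$ the least exponent
in $Q(t,a)$, and give up if $Q(t,a)=0$. Then Prop.~\ref{double} part 1 and
\eqref{diff} yield $\tau(w^\ell)$ and $J^{w^\ell}(a)$. The new program is the
procedure of Prop.~\ref{program} with $a$ and this jet stored in it. It makes no
calls to earlier programs, so each stage takes $m^{O(D)}$ operations.

Suppose that stage $\ell-1$ was successful. Stage $\ell$ can then fail only in
the following ways.
\begin{itemize}
\item[1.] The old program errs at one of the points $s^{-b}(a+1_Y)$. There are at
most $(m+1)2^m$ of them, and each is uniformly distributed and independent of
that program. The probability is at most $(m+1)2^m\sqrt\eta$.
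\item[2.] The lowest coefficient $P^{w^\ell}_0$ of $Q$ vanishes at $a$. The
probability is at most $m/N\leq\sqrt\eta$.
\item[3.] The program built from the true jet at $a$ errs on a fraction greater
than $\sqrt\eta$ of $\F^m$. By Prop.~\ref{program} and Markov's inequality, the
probability is at most $\sqrt\eta$.
\end{itemize}
The sum is at most $(m+3)2^m\sqrt\eta\leq2^{4m}/\sqrt N\leq1/(20(L+m))$. Hence all
stages are successful with probability at least $19/20$.
\end{proof}

Together with Prop.~\ref{algdep}, this gives the following. The equations need
not be known to the algorithm, and their degrees are unrestricted.

\begin{theorem}\label{dependent}
Fix $d$. Let $F\neq0$ be a multiaffine polynomial whose $2^d$ coefficients with
respect to any $d$ variables satisfy a nontrivial homogeneous polynomial equation.
If $\F$ is as large as in Theorem~\ref{main}, then a heaviest monomial of $F$ can
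be found, with probability at least $19/20$, in $(L+m)\,m^{O(1)}$ operations and
evaluations of $F$.
\end{theorem}

\section{Parity assignments, even cycles and disjoint paths}

From now on fields have characteristic $2$. The Pfaffian of an alternating matrix
is then the sum, without signs, over all pairings of its indices of the products
of the corresponding entries.

Consider a loopless graph with node set $V$, where $|V|$ is even, and edge set
$[m]$. Let the edges carry labels $g_e$ in an abelian group $\Gamma$ of order $r$,
written multiplicatively, and let $\gamma\in\Gamma$. Let
$q=\sum_{|Y|\leq\kappa}q_Yx^Y$ be a polynomial over the field with two elements.
We call a perfect matching $X$ \emph{admissible} if $\prod_{e\in X}g_e=\gamma$ and
$q(1_X)=1$. The sum of $x^X$ over the admissible matchings will be called a
\emph{matching polynomial of type} $(r,\kappa)$.

\begin{lemma}\label{rank}
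A matching polynomial $F$ of type $(r,\kappa)$ satisfies
\[
\rho_F(d,j)\leq r\binom{d}{\leq\kappa}\binom{2d}{\leq 2j+2\kappa}.
\]
\end{lemma}
\begin{proof}
Fix a set $S$ of $d$ edges. First let $q=1$ and $\kappa=0$, and denote the
matching polynomial by $F^\gamma$. Let $A$ be the alternating $V\times V$ matrix
whose $(u,v)$ entry is the sum of $g_ex_e$ over the edges $e$ joining $u$ and $v$.
Its entries lie in the group algebra $K[\Gamma]$, with $K=\F(x)$, and $F^\gamma$
is the coefficient of $\gamma$ in $\Pf A$. The $(U,T)$ entry of
$H_{F^\gamma}(S,j)$ is the coefficient of $\gamma$ in $g^Ug^Tp_{UT}$. Here
$p_{UT}$ is the Pfaffian of $A$ with the nodes covered by $U\cup T$ deleted if
$U\cup T$ is a matching, and $p_{UT}=0$ otherwise.

We bound the rank of the matrix so defined for an arbitrary alternating $A$. As
ranks do not increase under specialization, we may assume that the coefficients of
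the entries above the diagonal of $A$ are independent indeterminates, adjoined to
$K$. Then $\Pf A$ is a unit of $K[\Gamma]$. Indeed, the determinant of
multiplication by $\Pf A$ is a polynomial in the indeterminates, and it equals $1$
when $A$ is the $0$--$1$ matrix of a pairing of $V$. The matrix $Z=A^{-1}$ is
alternating.

Each edge has two \emph{ends}, and ends of different edges are regarded as
different. Let $\widehat U$ be the set of ends of the edges in $U$. For a set $I$
of ends, let $Z[I]$ be the $I\times I$ matrix whose entry for ends at nodes $u$
and $v$ is $Z_{uv}$. Then
\[
p_{UT}=\Pf A\cdot\Pf Z[\widehat U\cup\widehat T].
\]
If $U\cup T$ is a matching, this is Jacobi's identity for complementary Pfaffians.
Otherwise two ends lie at the same node, and both sides are zero. Classify the
pairings of $\widehat U\cup\widehat T$ by the set $I$ of those ends in
$\widehat U$ that are paired with ends in $\widehat T$. This gives
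\[
\Pf Z[\widehat U\cup\widehat T]=
\sum_{I\subseteq\widehat U,\ |I|\leq2j}\Pf Z[\widehat U\setminus I]\cdot h(I,T),
\]
where $h(I,T)$ is the sum over the pairings of $I\cup\widehat T$ with no pair
inside $I$. The first factor does not depend on $T$, and the second does not
depend on $U$. So $(g^Ug^Tp_{UT})$ is a product of two matrices over $K[\Gamma]$
with inner dimension $\binom{2d}{\leq2j}$. The coefficient of $\gamma$ in a
product of two elements of $K[\Gamma]$ is a sum of $r$ products of their
coefficients. Hence $\rho_{F^\gamma}(d,j)\leq r\binom{2d}{\leq2j}$.

For general $q$ we have
\begin{equation}\label{qF}
F=\sum_Yq_Y\,x^Y\partial_YF^\gamma .
\end{equation}
Put $\Phi=(F_U)_U$ and $\Psi=(F^\gamma_U)_U$. For $Y'\subseteq S$, let
$\Delta_{Y'}$ be the diagonal matrix whose $U$th diagonal entry is $1$ if
$Y'\subseteq U$ and $0$ otherwise. Then
$\Phi=\sum_Yq_Yx^{Y\setminus S}\Delta_{Y\cap S}\,\partial_{Y\setminus S}\Psi$. If
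$T\cap S=\emptyset$ and $|T|\leq j$, then $\partial_T\Phi$ is therefore a
combination of the vectors $\Delta_{Y'}\partial_{T'}\Psi$ with $|Y'|\leq\kappa$,
$T'\cap S=\emptyset$ and $|T'|\leq j+\kappa$. By Prop.~\ref{basic} part 1,
$\rho_F(d,j)\leq\binom d{\leq\kappa}\rho_{F^\gamma}(d,j+\kappa)$.
\end{proof}

\begin{proposition}\label{sums}
Let $F$ be a sum of $s$ polynomials, each obtained from a matching polynomial of
type $(r,\kappa)$ by substituting constants for some variables. Then $F$ is
$D$-deficient with $D=O(1+\kappa+\log rs)$.
\end{proposition}
\begin{proof}
Take $j=\max(1,\kappa,\lceil\log_2rs\rceil)$, $d=32j$ and $D=d+2^{32}j$. We use
Prop.~\ref{basic} part 2, Lemma~\ref{rank} and the inequalities
$(a/k)^k\leq\binom a{\leq k}\leq(\mathrm{e}a/k)^k$ for $1\leq k\leq a$. They give
\[
\rho_F(d,j)\leq2^j(32\mathrm{e})^j(16\mathrm{e})^{4j}<(10^9)^j<2^d
\leq\binom{D-d}{\leq j}.\qedhere
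\]
\end{proof}

In the remaining theorems, \emph{solving} a problem means finding an optimal
solution, or reporting that there is no solution, with probability of error at
most $1/3$. All numbers are written in binary.

\begin{theorem}\label{matching}
Let a graph without isolated nodes have $m$ edges with integer weights of at most
$L$ digits, and let $\Gamma$ be given by its multiplication table. The problem of
finding an admissible perfect matching of maximum weight can be solved in time
$m^{O(1+\kappa+\log r)}L^{O(1)}$. This is polynomial for fixed $r$ and $\kappa$.
\end{theorem}
\begin{proof}
Take a field $\F$ of order $2^\nu$, with $\nu=O(m+\log L)$, that is large enough
for Theorem~\ref{main}. One can use the polynomials $y^{2\cdot3^i}+y^{3^i}+1$,
which are irreducible modulo $2$. Pfaffians over a commutative ring can be computed
in a polynomial number of ring operations without division \cite{MSV}. So the
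matching polynomial $F$ can be evaluated within the stated time, by \eqref{qF}
and \eqref{diff}. If $F$ vanishes at a random point, report that there is no
solution. Otherwise apply Theorem~\ref{main} with the parameters of
Prop.~\ref{sums}.
\end{proof}

For an $n\times n$ matrix $A$ over a ring, let $\even A$ and $\odd A$ be the sums
of $\prod_ia_{i\pi(i)}$ over the even and over the odd permutations. At a
permutation matrix, the polynomial
\begin{equation}\label{inv}
q=\sum_{i<i',\ k>k'}x_{ik}x_{i'k'}
\end{equation}
counts inversions. Hence, for a matrix of variables, $\odd A$ and $\even A$ are
matching polynomials of type $(1,2)$, given by $q$ and $1+q$.

\begin{theorem}\label{parity}
The following problems can be solved in randomized polynomial time.
\begin{itemize}
\item[1.] Given a square matrix over $\Z\cup\{-\infty\}$, find an even permutation
of maximum weight and an odd permutation of maximum weight.
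\item[2.] Given a digraph with integer arc lengths and no negative cycle, find a
shortest simple cycle with an even number of arcs.
\end{itemize}
\end{theorem}
\begin{proof}
1.: Apply Theorem~\ref{matching}, with \eqref{inv} and with $1+q$, to the bipartite
graph of the finite entries.

2.: Let $a_{ii}=0$. For $i\neq k$, let $-a_{ik}$ be the least length of an arc from
$i$ to $k$, with $a_{ik}=-\infty$ if there is none. An even cycle, completed by
fixed points, is an odd permutation. Conversely, an odd permutation contains an
even cycle, and replacing its other cycles by fixed points does not decrease its
weight. So any even cycle of a best odd permutation of finite weight is optimal.
\end{proof}

After visualization, deciding whether the two weights in part 1 are equal amounts
to detecting an even cycle, which is possible in polynomial time by
\cite{RST,McC}. Butkovi\v{c} \cite{But08} solved part 1 for special classes of
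matrices. Part 2 was obtained for unit lengths in \cite{BHK}.

We turn to paths in undirected graphs. The generating polynomials in the next
proof are adapted from Bj\"orklund and Husfeldt \cite{BH} and from Wahlstr\"om
\cite{Wah}. For unit lengths, part 1 is the theorem of \cite{BH}, and part 2 is
due to Bj\"orklund, Husfeldt and Taslaman \cite{BHT}.

\begin{theorem}\label{paths}
For a simple undirected graph with nonnegative integer edge lengths, the following
problems can be solved in randomized polynomial time.
\begin{itemize}
\item[1.] Given distinct nodes $1,2,3,4$, find node-disjoint paths from $1$ to $2$
and from $3$ to $4$ of minimum total length.
\item[2.] Given $k$ nodes, where $k\geq2$ is fixed, find a shortest simple cycle
through all of them.
\end{itemize}
\end{theorem}
\begin{proof}
Multiplying the lengths by a number greater than the number of edges and then
adding $1$, we may assume that they are positive. Subdivide every edge and assign
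its length to the new node. The old nodes get length $0$. In part 1 the
\emph{terminals} are $1,2,3,4$. In part 2 we replace each given node by two
nonadjacent \emph{twins} with the same neighbours, and these $2k$ nodes are the
terminals. Let $V'$ be the set of the other nodes.

Take a variable $\xi_{uv}=\xi_{vu}$ for each edge and a variable $x_v$ for each
$v\in V'$. Let $A$ be the symmetric matrix with entries $\xi_{uv}$ at the edges,
$x_v$ at the diagonal positions in $V'$, and zeros elsewhere. Let $\pi$ be a pairing
of the terminals. A \emph{configuration} for $\pi$ consists of disjoint paths
joining the pairs of $\pi$, and a cover of the remaining nodes by disjoint directed
cycles, where loops and cycles of two arcs are allowed. Its monomial is the product
of the entries of $A$ along the paths and cycles. Let $\Pi_\pi\in\Z[\xi,x]$ be the
sum of these monomials.

If $I$ consists of half of the terminals and $I'$ of the others, let $A_I$ be the
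submatrix with rows $I\cup V'$ and columns $I'\cup V'$. A term of its permanent
consists of paths from $I$ to $I'$ and cycles in $V'$. Hence
\begin{equation}\label{per}
\per A_I=\sum\{\Pi_\pi\mid\text{each pair of $\pi$ has exactly one node in $I$}\}.
\end{equation}

For part 1 and $i=2,3,4$, write $A_i$ for $A_{\{1,i\}}$, and $\Pi_i$ for the
polynomial of the pairing that joins $1$ to $i$. Put $\Pi=\Pi_2$. By \eqref{per},
\[
2\Pi=\per A_3+\per A_4-\per A_2 .
\]
In the rows and columns of $A_i$, list the terminals first, in increasing order,
and then $V'$ in a fixed order. Define $\Pi'_i$ like $\Pi_i$, but give a
configuration with $c$ cycles the sign $(-1)^{|V'|-c}$. The permutation
corresponding to a configuration has $c+2$ cycles if node $1$ is joined to the first
column terminal, and $c+1$ cycles otherwise. Therefore
\[
\det A_2=\Pi'_3-\Pi'_4,\qquad\det A_3=\Pi'_2-\Pi'_4,\qquad\det A_4=\Pi'_2-\Pi'_3,
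\]
and so $\det A_3-\det A_2=\det A_4$. Since $\per=\det+2\odd$ and
$\even=\det+\odd$, we obtain
\[
\Pi=\even A_4+\odd A_3-\odd A_2 .
\]

For part 2, let $\Pi$ be the sum of $\per A_I$ over the $2^{k-1}$ sets $I$ that
contain one twin of each given node, the choice for the first node being fixed. If
$\pi$ and the pairing of twins together form $c$ cycles, then $\Pi_\pi$ occurs
$2^{c-1}$ times in $\Pi$, by \eqref{per}. So, modulo $2$, $\Pi$ is the sum over the
configurations whose paths become one cycle when the twins are identified.

In both cases, reduce $\Pi$ modulo $2$ and substitute random elements of a
sufficiently large field $\F$ for the $\xi_{uv}$. The result $F$ is multiaffine in
the $x_v$. It is a sum of a bounded number of specialized matching polynomials of
type $(1,2)$. Hence it can be evaluated in polynomial time, and by
Prop.~\ref{sums} it is $D$-deficient with $D$ bounded.

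Every $X\in\supp F$ is the set of loops of a configuration whose paths give a
feasible solution. Conversely, take an optimal solution and put loops on the set
$X_0$ of all unused nodes. The monomial of this configuration determines it, so it
has odd coefficient in $\Pi$. By the Schwartz--Zippel lemma, $X_0\in\supp F$ with
probability at least $19/20$.

If $F$ vanishes at a random point, report that there is no solution. Otherwise use
Theorem~\ref{main} to find $X\in\supp F$ of maximum total length. When
$X_0\in\supp F$, the length of $V'\setminus X$ is at most the optimum, and the edges
whose subdividing nodes lie in $V'\setminus X$ contain a feasible solution. As the
edge lengths are positive, these edges form an optimal solution.
\end{proof}

The number of arithmetic operations in Theorems \ref{matching}--\ref{paths} can be
made independent of the weights. Indeed, given $w\in\mathbb{Q}^m$, the algorithm of
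Frank and Tardos \cite{FT} finds in strongly polynomial time an integer vector with
entries of $O(m^3)$ digits which orders the subsets of $[m]$ in the same way as $w$.

Theorem~\ref{matching} gives no polynomial bound when $r$ grows with the graph. So it
does not decide whether all coefficients of the characteristic maxpolynomial can be
found in polynomial time, which is the job rotation problem \cite{BL}. Nor do we know
how to avoid randomness. Deterministic algorithms for exact matching, without large
weights, are the subject of the recent preprints \cite{Du,Goel}.

We close with an example of why matrix scaling alone does not lead to
Theorem~\ref{parity}. For the ordinary assignment problem, once the entries that lie
on no optimal permutation are deleted, a scaling makes all remaining entries equal.
Now let $c$ be a large positive integer and
\[
A=\begin{pmatrix}c&0&0\\0&c&0\\0&0&c\end{pmatrix}.
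\]
The three odd permutations all have weight $c$, and they cover all nine entries, so
no entry can be deleted. The even permutations have weights $3c$, $0$ and $0$.
Differences between weights of permutations are unchanged by scaling, so every
scaling of $A$ has two entries that differ by at least $c$. The visualized form of
the polynomial of odd permutations, on the other hand, does not depend on $c$.

\end{document}
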